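\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Ex}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\tP}{\widetilde{P}}
\newcommand{\tF}{\widetilde{F}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\lp}{lp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\polylog}{polylog}

\begin{document}

\title{Multi-Pass Quantum Streaming Lower Bounds for All CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
For every finite constraint satisfaction problem, we show that a $p$-pass quantum streaming algorithm needs $\tilde\Omega(N^{1/3}/p)$ qubits to approximate the optimum of an $N$-variable instance better than the basic linear program does. Classical algorithms are known to approach the ratio of that program with constantly many passes and polylogarithmic space. Hence classical and quantum multi-pass algorithms have the same approximation threshold for every CSP, in contrast with the one-pass case. For Max-Cut the threshold is $1/2$.
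\end{abstract}

\section{Introduction}

A {\bf\itshape streaming algorithm for a constraint satisfaction problem} (CSP) reads the constraints of an instance one at a time, possibly over several passes. It must estimate the largest fraction of them that can be satisfied, with too little memory to store even one assignment. Table~\ref{tab:bounds} lists the main space lower bounds for this task. For classical algorithms with many passes, Fei, Minzer, and Wang~\cite{FMW26a} proved that the best ratio achievable in small space is the integrality gap of the basic linear program. Quantum memory is known to improve the achievable ratio when there is a single pass~\cite{KPV24}. In this work we determine the threshold for quantum algorithms with many passes. To our knowledge it was not known even for Max-Cut.

\subsection{Our result}

Fix a finite alphabet $\Sigma$ and a family $\calF$ of predicates $\Sigma^k\to\{0,1\}$. An \emph{instance} $T$ is a list of constraints $C=(\varphi,v_1,\dots,v_k)$, where $\varphi\in\calF$ and the $v_j$ are distinct variables. Its value $\val(T)$ is the largest fraction of constraints satisfied by one assignment.

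A solution of the \emph{basic LP} gives each variable $v$ a distribution $\mu_v$ on $\Sigma$, and each constraint $C$ a distribution $\mu_C$ on $\Sigma^k$ whose $j$-th marginal is $\mu_{v_j}$. Its value is the average over $C$ of $\Ex_{\tau\sim\mu_C}[\varphi(\tau)]$. We write $\lp(T)$ for the optimum. The \emph{integrality gap} $\alpha_\calF$ is the infimum of $\val(T)/\lp(T)$ over instances with $\lp(T)>0$.

A \emph{quantum streaming algorithm} has $S$ qubits of memory and makes $p$ passes. On reading a constraint it applies a quantum channel to its memory. The channel may depend arbitrarily on the constraint, on the number of the pass, and on a free random seed. The answer comes from a final measurement. (A clock costs $O(\log N)$ more qubits on the instances we use.)

\begin{theorem}[LP gaps are hard for quantum streaming]\label{thm:main}
Let $T$ be an instance with $\lp(T)=c$ and $\val(T)=s$, and let $\varepsilon>0$. There is a constant $K$ such that the following holds for all large $N$. If a quantum streaming algorithm distinguishes, with error at most $1/3$, the $N$-variable instances of value $\ge c-\varepsilon$ from those of value $\le s+\varepsilon$, then
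\[
p\cdot S~\ge~N^{1/3}/\log^{K+2}N .
\]
This holds even if each variable occurs in at most $K$ constraints. If $c=1$, then ``value $\ge c-\varepsilon$'' can be replaced by ``satisfiable''.
\end{theorem}

An algorithm \emph{achieves ratio $\alpha$} if, with probability at least $2/3$, it outputs a number between $\alpha$ times the value and the value. Apply Theorem~\ref{thm:main} to an instance with $s/c\le\alpha_\calF+\varepsilon/2$, using a small enough additive error. This gives the following.

\begin{corollary}\label{cor:main}
For every $\calF$ and $\varepsilon>0$, a $p$-pass quantum streaming algorithm that achieves ratio $\alpha_\calF+\varepsilon$ needs $N^{1/3}/(p\cdot\polylog N)$ qubits.
\end{corollary}

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.1}
\begin{tabular}{llllll}
\toprule
\bf Memory & \bf Passes & \bf Problem & \bf Ratio & \bf Space & \bf References\\
\midrule
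classical & $1$ & Max-Cut & $1/2+\varepsilon$ & $\Omega(N)$ & \cite{KKS15,KK19}\\
quantum & $1$ & Max-Cut & $1/2+\varepsilon$ & $\Omega(N)$ & \cite{KP22}\\
classical & $p$ & Max-Cut & $1/2+\varepsilon$ & $\Omega(N^{1/3}/p)$ & \cite{FMW25}\\
classical & $p$ & every CSP & $\alpha_\calF+\varepsilon$ & $\Omega(N^{1/2}/p)$ & \cite{FMW26a,FMW26b}\\
\midrule
quantum & $p$ & every CSP & $\alpha_\calF+\varepsilon$ & $\tilde\Omega(N^{1/3}/p)$ & this work\\
\bottomrule
\end{tabular}
\caption{Space lower bounds for streaming approximation of CSPs. Where a row cites two papers, the bound shown is from the later one.}
\label{tab:bounds}
\end{table}

\subsection{What does it mean?}

\paragraph{No exponential advantage.}
For every $\calF$ and $\varepsilon>0$, a classical algorithm achieves ratio $\alpha_\calF-\varepsilon$ with $O(1)$ passes and $\polylog N$ space~\cite{FMW26a}, building on Yoshida~\cite{Yos11}. Below $\alpha_\calF$, then, classical memory is already cheap. Above $\alpha_\calF$, Corollary~\ref{cor:main} says that quantum memory must be polynomially large, even with $N^{0.33}$ passes.

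This is not a general feature of streaming. In one pass, polylogarithmically many qubits achieve ratio $0.4844$ for Max-DiCut~\cite{KPV24}, while classical algorithms need $\Omega(\sqrt N)$ space to beat $4/9$~\cite{CGV20}. Exponential quantum savings are also known for other streaming tasks~\cite{BDJ26,WY26}.

\paragraph{Related techniques.}
Our proof resembles that of the $\mathsf{BPP}$ lifting theorem of G\"o\"os, Pitassi, and Watson~\cite{GPW17}. They set the outer problem aside, cut the input space into \emph{slices} of an index gadget, and simulate the protocol on each slice. The simulation rests on one lemma about the marginal distribution of the pointers on a slice. We arrange for the constraints of a CSP to be generated by index-gadget pointers, and our argument has analogous steps. Their density-restoring partition walks down a tree of rectangles, as do the classical bounds of~\cite{FMW25,FMW26a}. A quantum algorithm provides no such tree, so our simulation outputs a polynomial in place of a decision tree.

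Three ingredients are borrowed. Blowing up an LP gap instance into a random sparse instance is from~\cite{Yos11,FMW26a}, and dividing that instance among players who each hold a sparse matching goes back to~\cite{KKS15}. Approximating quantum protocols by polynomials goes back to~\cite{Raz03,She11}. Treating a parameter of the input distribution as the variable of a polynomial is the method of Aaronson and Shi~\cite{AS04}. Our hidden colors are modeled on the hidden components that Ambainis, Childs, and Liu~\cite{ACL11} used for expansion testing.

\paragraph{The exponent.}
Our bound is smaller than the classical bound of $\sqrt N/p$, and the power of the logarithm depends on $\varepsilon$. The exponent $1/3$ is optimal for the underlying communication problem (Section~\ref{sec:applications}). We do not know whether it is optimal for streaming.

\section{Reformulation}\label{sec:reform}

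The proof uses very little about either the predicates or quantum mechanics. We therefore restate the theorem as a property of pointers into a hidden table.

\subsection{Slices}

Fix $T$, its variable set $V$, and an optimal LP solution. Put $\eta\coloneqq1/20$ and $\lambda\coloneqq(\eta e^{-\eta})^k$. Repeating all constraints equally often changes neither $c$ nor $s$. So we may assume that the number $K$ of constraints satisfies
\begin{equation}\label{eq:K}
K~>~8k|V|\ln|\Sigma|\,/\,(\varepsilon\lambda)^2 .
\end{equation}
Write the $i$-th constraint as $(\varphi_i,v_{i,1},\dots,v_{i,k})$ and its local distribution as $\mu_i$. Let $\mu_*$ be the smallest nonzero probability in any $\mu_v$. All of these are constants. The growing parameter is $n\coloneqq\lfloor N/|V|\rfloor$, which we take to be large. Logarithms are to base $2$.

\paragraph{Inputs.}
The new variables are the \emph{copies} $u\in V\times[n]$, padded with unused variables to make $N$ in all. There are $K$ players. Player $i$ owns $n$ \emph{cells} $(i,a)$, $a\in[n]$, and has one \emph{pointer}
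\[
Y_{i,u}\in[n]\cup\{\bot\}\qquad\text{for each }u\in U_i\coloneqq\{v_{i,1},\dots,v_{i,k}\}\times[n].
\]
The input of player $i$ is $Y_i\coloneqq(Y_{i,u})_{u\in U_i}$.

A cell $(i,a)$ is \emph{full} if, for every $j\in[k]$, exactly one copy $u_j$ of $v_{i,j}$ has $Y_{i,u_j}=a$. A full cell emits the constraint $(\varphi_i,u_1,\dots,u_k)$. The instance $I(Y)$ lists the constraints emitted by player~$1$, then those of player~$2$, and so on. Each copy occurs in at most one constraint per player.

The \emph{null distribution} $\nu$ makes all pointers independent. Each is $\bot$ with probability $1-\eta$ and is otherwise uniform in $[n]$.

\paragraph{Hidden data.}
Let $g\ge1$ be a number of \emph{colors}. We sample the following independently, and show none of it to the players.
\begin{itemize}
\item Each copy $u$ of $v$ gets a \emph{state} $x_u=(\sigma_u,\chi_u)$, with $\sigma_u\sim\mu_v$ and $\chi_u$ uniform in $[g]$.
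\item Each cell gets a \emph{table entry} $t_{i,a}=(\tau_{i,a},\chi_{i,a})$, with $\tau_{i,a}\sim\mu_i$ and $\chi_{i,a}$ uniform in $[g]$.
\end{itemize}
For a copy $u$ of $v=v_{i,j}$, define the weights
\[
\psi^0_{i,u}(a)\coloneqq g\cdot\one[\chi_u=\chi_{i,a}],
\qquad
\psi^1_{i,u}(a)\coloneqq g\cdot\one[\chi_u=\chi_{i,a}]\cdot\frac{\one[\sigma_u=\tau_{i,a}(j)]}{\mu_v(\sigma_u)} .
\]
Fix $b\in\{0,1\}$. The \emph{slice} $\omega_{x,t}$ is the product, over all pointers, of the measures
\begin{equation}\label{eq:slice}
\omega_{i,u}(a)\coloneqq\frac{\eta}{n}\,\psi^b_{i,u}(a)\quad(a\in[n]),
\qquad
\omega_{i,u}(\bot)\coloneqq1-\sum_{a\in[n]}\omega_{i,u}(a).
\end{equation}
On a slice, every pointer other than $\bot$ selects a table entry that agrees with $x_u$. It agrees in color if $b=0$, and in both color and value if $b=1$. So this is a slice of an index gadget in which one player's pointers share a table and most pointers are erased.

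Each factor in~\eqref{eq:slice} has total mass $1$, but $\omega_{i,u}(\bot)$ can be negative. Call the table $t$ \emph{balanced} if $\frac1n\sum_a\psi^b_{i,u}(a)\le2$ for every pointer $(i,u)$ and every possible state $x_u$. For a balanced table, $\omega_{x,t}$ is a probability distribution. In all cases we write $\omega_{x,t}(f)\coloneqq\sum_Y\omega_{x,t}(Y)f(Y)$.

The distribution $\calD^b_g$ samples $(x,t)$ and then $Y\sim\omega_{x,t}$. If $t$ is unbalanced, it sets every pointer to $\bot$ instead. Note that $\calD^0_1=\nu$. The hard instances come from the case of a single color.

\begin{lemma}[Gap]\label{lem:gap}
With probability $1-o(1)$, we have $\val(I(Y))\ge c-\varepsilon$ for $Y\sim\calD^1_1$, and $\val(I(Y))\le s+\varepsilon$ for $Y\sim\calD^0_1$. In both cases $I(Y)$ has $(\lambda+o(1))Kn$ constraints. If $c=1$, the first instance is satisfiable.
\end{lemma}

The proof is a routine concentration argument, given in Section~\ref{sec:gap}.

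\subsection{The reformulation}

\begin{definition}[Cost]
A function $P(Y_1,\dots,Y_K)\in[0,1]$ has \emph{cost at most $\kappa$} if it can be written as a finite sum
\begin{equation}\label{eq:cost}
P(Y)=\sum_\ell\gamma_\ell\prod_{i=1}^Kf_{i,\ell}(Y_i),
\qquad\text{where}\quad|f_{i,\ell}|\le1\quad\text{and}\quad\sum_\ell|\gamma_\ell|\le2^\kappa .
\end{equation}
The coefficients and the factors may be complex.
\end{definition}

\begin{lemma}\label{lem:cost}
For a fixed seed, the probability that a $p$-pass, $S$-qubit algorithm accepts $I(Y)$ has cost at most $2(pK+1)S$.
\end{lemma}
\begin{proof}
The run is a composition of channels $\Phi_1,\dots,\Phi_{pK}$, each determined by one player's input. Let $\rho$ be the initial state and let $0\preceq M\preceq\mathrm{Id}$ be the accepting measurement operator. Expanding in the basis of the $4^S$ matrix units gives
\[
P=\sum_{e_0,\dots,e_{pK}}\Tr(e_0^*\rho)\,\Tr(Me_{pK})\prod_{r=1}^{pK}\Tr\bigl(e_r^*\,\Phi_r(e_{r-1})\bigr).
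\]
Channels do not increase the trace norm, so every factor has modulus at most $1$. Now group the factors by player.
\end{proof}

Our simulation turns a function of low cost into a univariate polynomial in the number of colors. From now on set
\[
G\coloneqq\lfloor n^{2/3}\rfloor,\qquad\kappa\coloneqq n^{1/3}/\log^{K+1}n .
\]

\begin{theorem}\label{thm:goal}
Let $P$ have cost at most $\kappa$. There is a real polynomial $Q$ of degree at most $D=O(n^{1/3}/\log^2n)$, with $Q(0)=0$, such that for every $g\in\{1,\dots,G\}$,
\[
\bigl|\,\Ex_{\calD^1_g}[P]-\Ex_{\calD^0_g}[P]-Q(g)\,\bigr|~\le~O(1/n).
\]
\end{theorem}

Theorem~\ref{thm:main} follows by a standard argument~\cite{EZ64}. We have $|Q(g)|\le2$ at all integers $0\le g\le G$. Let $B$ be the maximum of $|Q|$ on the real interval $[0,G]$. Markov's inequality for polynomials states that $|Q'|\le2D^2B/G$ on this interval. Every point of the interval is within $1/2$ of an integer, so $B\le2+D^2B/G$. Since $D^2/G=o(1)$, this gives $B\le4$. Using $Q(0)=0$ we get $|Q(1)|\le8D^2/G$, and hence
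\begin{equation}\label{eq:adv}
\bigl|\,\Ex_{\calD^1_1}[P]-\Ex_{\calD^0_1}[P]\,\bigr|~=~o(1)
\qquad\text{for every $P$ of cost at most $\kappa$.}
\end{equation}

Now suppose an algorithm as in Theorem~\ref{thm:main} has $pS<N^{1/3}/\log^{K+2}N$. By Lemma~\ref{lem:gap} it distinguishes $\calD^1_1$ from $\calD^0_1$ with advantage at least $1/3-o(1)$. By averaging, it does so for some fixed seed. By Lemma~\ref{lem:cost}, its acceptance probability for that seed has cost at most $\kappa$. This contradicts~\eqref{eq:adv}.

\subsection{Extensions}\label{sec:extensions}

The bound~\eqref{eq:adv} also covers $K$-party quantum protocols with unlimited private workspace and no prior entanglement. Suppose the players send $q$ qubits in total, on a fixed schedule. Expand each transmitted qubit in the standard basis, as in~\cite{Yao93,Kre95}. The final state is then a sum of $2^q$ product vectors, whose $i$-th factor has norm at most $1$ and depends only on $Y_i$. If one player measures the answer, the acceptance probability is a sum of $4^q$ products of inner products, so it has cost at most $2q$. Therefore distinguishing $\calD^1_1$ from $\calD^0_1$ takes $n^{1/3}/\polylog n$ qubits of communication, in any number of rounds.

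\section{Simulation}

This section proves Theorem~\ref{thm:goal}. Fix $P$ together with a representation~\eqref{eq:cost}.

\subsection{Executive summary}

On a slice the players are independent, so each term of~\eqref{eq:cost} contributes a product $\prod_i\omega_{x,t}(f_{i,\ell})$. We would like to replace each factor by something that looks at few pointers. The following property of slices allows this.

\begin{quote}
{\bf Marginals lemma (informal).} Averaged over the hidden states, one player's pointers are exactly null. On a typical single slice, a bounded function of those pointers has nearly the same expectation as its low-degree part. The error is exponentially small in the degree.
\end{quote}

\paragraph{Truncation.}
An exponentially small error can absorb the weight $2^\kappa$ in~\eqref{eq:cost}. However, a truncated factor is no longer bounded by $1$, so it magnifies the errors made in the other factors. We truncate the players one at a time and let the degree grow by a factor $O(\log n)$ at each step. Since $K$ is constant, the total loss is polylogarithmic.

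\paragraph{Cycles.}
A monomial in the pointers describes a graph between copies and cells. If the graph is a forest, the LP constraints force its expectation to be the same for $b=0$ and $b=1$. Each independent cycle multiplies the expectation by $g$. So the advantage of the truncated function is a polynomial in $g$ with no constant term.

\subsection{Tools}

We use the Efron--Stein decomposition with respect to $\nu$ (see~\cite[Chapter~8]{OD14}). A function $f$ of $Y_i$ equals $\sum_{J\subseteq U_i}f_J$, where
\[
f_J\coloneqq\sum_{J'\subseteq J}(-1)^{|J\smallsetminus J'|}\,\Ex_\nu\bigl[f\mid(Y_{i,u})_{u\in J'}\bigr].
\]
The component $f_J$ depends only on the pointers in $J$, and it has mean zero in each of them. The components are orthogonal in $L^2(\nu)$. If $|f|\le1$ then $|f_J|\le2^{|J|}$. We write $f^{\le m}\coloneqq\sum_{|J|\le m}f_J$. This truncation does not depend on $b$ or $g$.

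In the next three lemmas, $b\in\{0,1\}$ and $g\le G$ are arbitrary.

\begin{lemma}[Marginals]\label{lem:marginals}
Let $t$ be balanced and let $f$ be a function of one player's input with $|f|\le1$. Then $\Ex_x[\omega_{x,t}(f)]=\Ex_\nu[f]$, and for every integer $m\ge0$,
\[
\Ex_x\bigl|\omega_{x,t}(f)-\omega_{x,t}(f^{\le m})\bigr|^2~\le~4^{-m}.
\]
\end{lemma}

We prove this in Section~\ref{sec:marginals}. The other two tools are crude estimates.

\begin{lemma}\label{lem:crude}
Let $f$ be a function of one player's input with $|f|\le1$. For all $x$ and $t$, balanced or not, $|\omega_{x,t}(f^{\le m})|\le n^{3m}$.
\end{lemma}
\begin{proof}
Since $\psi^b\le g/\mu_*$, each factor $\omega_{i,u}$ has total variation at most $1+2\eta g/\mu_*\le n/2$. Factors outside $J$ have total mass $1$ and do not affect $\omega_{x,t}(f_J)$. Hence $|\omega_{x,t}(f_J)|\le2^{|J|}(n/2)^{|J|}=n^{|J|}$. Summing over $J$ gives at most $\sum_{j\le m}\binom{kn}{j}n^j\le(1+kn^2)^m\le n^{3m}$.
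\end{proof}

\begin{lemma}\label{lem:balanced}
The table is unbalanced with probability at most $\exp(-\Omega(n^{1/3}))$.
\end{lemma}
\begin{proof}
The sum $\sum_a\psi^b_{i,u}(a)$ is determined by the table, the player $i$, the position $j$ of $u$, and the state $x_u$. There are at most $Kk|\Sigma|g$ choices of $(i,j,x_u)$. For each choice, the $n$ summands are independent. They equal $1/q$ with probability $q$ and $0$ otherwise, for some $q\ge\mu_*/g$. By the Chernoff bound, their average exceeds $2$ with probability at most $e^{-qn/3}\le e^{-\mu_*n^{1/3}/3}$. A union bound finishes the proof.
\end{proof}

\subsection{The simulation}

Set
\[
d\coloneqq\lceil\kappa\rceil+\lceil\log n\rceil,\qquad
L\coloneqq1+3\lceil\log n\rceil,\qquad
D_i\coloneqq dL^{i-1},\qquad
D\coloneqq\sum_{i=1}^KD_i .
\]
Then $D\le2dL^{K-1}=O(n^{1/3}/\log^2n)$. Summing a geometric series gives
\begin{equation}\label{eq:degrees}
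n^{3(D_1+\dots+D_{i-1})}~\le~2^{(L-1)(D_1+\dots+D_{i-1})}~=~2^{D_i-d}.
\end{equation}
The simulation of $P$ is the function
\[
\tP(Y)\coloneqq\sum_\ell\gamma_\ell\prod_{i=1}^Kf_{i,\ell}^{\le D_i}(Y_i).
\]
It is the image of $P$ under a tensor product of real linear maps, so it is real-valued. Define
\[
R^b(g)\coloneqq\Ex_{x,t}\bigl[\omega_{x,t}(\tP)\bigr],
\]
where the slices have parameters $b$ and $g$. This expectation includes the unbalanced tables, which is what will make it exactly a polynomial in $g$.

It remains to show that $R^b(g)$ is close to $\Ex_{\calD^b_g}[P]$, and that $Q\coloneqq R^1-R^0$ has the required form.

\subsection{Correctness: Acceptance probability}

\begin{lemma}\label{lem:correct}
For $b\in\{0,1\}$ and $g\le G$, we have $\bigl|\Ex_{\calD^b_g}[P]-R^b(g)\bigr|\le O(1/n)$.
\end{lemma}
\begin{proof}
First fix a balanced table $t$ and one index $\ell$. Put
\[
F_i(x)\coloneqq\omega_{x,t}(f_{i,\ell}),\qquad\tF_i(x)\coloneqq\omega_{x,t}(f_{i,\ell}^{\le D_i}).
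\]
The slice is a product over the players, so the $\ell$-th terms of $\omega_{x,t}(P)$ and $\omega_{x,t}(\tP)$ are $\gamma_\ell\prod_iF_i$ and $\gamma_\ell\prod_i\tF_i$. We telescope the difference:
\[
\prod_iF_i-\prod_i\tF_i~=~\sum_{i=1}^K\Bigl(\prod_{h<i}\tF_h\Bigr)\,(F_i-\tF_i)\,\Bigl(\prod_{h>i}F_h\Bigr).
\]
Consider the $i$-th summand.
\begin{itemize}
\item The first factor has modulus at most $2^{D_i-d}$ for every $x$, by Lemma~\ref{lem:crude} and~\eqref{eq:degrees}.
\item The second satisfies $\Ex_x|F_i-\tF_i|\le2^{-D_i}$, by Lemma~\ref{lem:marginals} and Cauchy--Schwarz.
\item The third has modulus at most $1$, because $\omega_{x,t}$ is a probability distribution.
\end{itemize}
So each summand has expected modulus at most $2^{-d}$. Summing over $i$ and $\ell$,
\[
\Ex_x\bigl|\omega_{x,t}(P)-\omega_{x,t}(\tP)\bigr|~\le~2^\kappa\cdot K2^{-d}~\le~K/n
\qquad\text{for every balanced $t$.}
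\]

For an unbalanced table, we use $0\le P\le1$ and the bound $|\omega_{x,t}(\tP)|\le2^\kappa n^{3D}$ from Lemma~\ref{lem:crude}. By Lemma~\ref{lem:balanced}, such tables contribute at most
\[
\exp(-\Omega(n^{1/3}))\cdot(1+2^\kappa n^{3D})~=~\exp\bigl(-\Omega(n^{1/3})+O(n^{1/3}/\log n)\bigr)~\le~1/n .\qedhere
\]
\end{proof}

\subsection{Efficiency: Degree in the number of colors}

\begin{lemma}\label{lem:polynomial}
There is a real polynomial $Q$ of degree at most $D$, with $Q(0)=0$, such that $Q(g)=R^1(g)-R^0(g)$ for every integer $g\ge1$.
\end{lemma}
\begin{proof}
The function $\tP$ is a sum of functions that each depend on at most $D$ pointers. Using $\one[Y_{i,u}=\bot]=1-\sum_a\one[Y_{i,u}=a]$, we can write
\[
\tP=\sum_\Gamma p_\Gamma\prod_{(i,u,a)\in\Gamma}\one[Y_{i,u}=a].
\]
Here each $\Gamma$ consists of at most $D$ triples with distinct pointers $(i,u)$ and with $a\in[n]$. The real coefficients $p_\Gamma$ do not depend on $b$ or $g$. By~\eqref{eq:slice},
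\[
R^b(g)=\sum_\Gamma p_\Gamma\,(\eta/n)^{|\Gamma|}\;\Ex_{x,t}\prod_{(i,u,a)\in\Gamma}\psi^b_{i,u}(a).
\]

View $\Gamma$ as a bipartite graph with an edge between the copy $u$ and the cell $(i,a)$ for each triple. Suppose it has $z$ vertices and $y$ connected components. Let $\beta(\Gamma)\coloneqq|\Gamma|-z+y$ be its cycle rank. Then $0\le\beta(\Gamma)\le D$, and $\beta(\Gamma)=0$ exactly when $\Gamma$ is a forest.

All edges are monochromatic with probability $g^{y-z}$. Colors and values are independent. Therefore
\[
\Ex\prod_\Gamma\psi^0=g^{\beta(\Gamma)},\qquad
\Ex\prod_\Gamma\psi^1=g^{\beta(\Gamma)}\,w(\Gamma),\qquad
w(\Gamma)\coloneqq\Ex\prod_{(i,u,a)\in\Gamma}\frac{\one[\sigma_u=\tau_{i,a}(j)]}{\mu_v(\sigma_u)},
\]
where in each factor $u$ is a copy of $v=v_{i,j}$. The number $w(\Gamma)$ does not depend on $g$.

We claim that $w(\Gamma)=1$ for every forest. The empty forest has $w=1$. Any other forest has a leaf, and the value at that leaf occurs in only one factor. Average that factor over the value at the leaf.
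\begin{itemize}
\item If the leaf is a copy $u$, the average over $\sigma_u\sim\mu_v$ is $1$, because $\tau_{i,a}(j)$ lies in the support of $\mu_v$.
\item If the leaf is a cell $(i,a)$, the average over $\tau_{i,a}\sim\mu_i$ is $1$, because the $j$-th marginal of $\mu_i$ is $\mu_v$.
\end{itemize}
In both cases we may delete the edge, and the claim follows by induction. Hence
\[
Q(g)\coloneqq\sum_{\Gamma\,:\,\beta(\Gamma)\ge1}p_\Gamma\,(\eta/n)^{|\Gamma|}\,\bigl(w(\Gamma)-1\bigr)\,g^{\beta(\Gamma)}
\]
has all the required properties.
\end{proof}

Lemmas~\ref{lem:correct} and~\ref{lem:polynomial} together prove Theorem~\ref{thm:goal}.

\section{Marginals Lemma}\label{sec:marginals}

We now prove Lemma~\ref{lem:marginals}. Fix a balanced table $t$ and a player $i$. Norms of functions of pointers are taken in $L^2(\nu)$. Norms of functions of states are taken in $L^2$ of the distribution of $x$.

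The idea is that a single pointer is usually erased, so it is only weakly correlated with the state behind it. The pointers of one player have independent states behind them, so the correlation decays exponentially with the degree. This last step is the familiar tensorization of maximal correlation~\cite{Wit75}.

\subsection{One pointer}

For $u\in U_i$ and $h\colon[n]\cup\{\bot\}\to\mathbb{C}$, define a function of the state $x_u$ by
\[
(A_uh)(x_u)\coloneqq h(\bot)+\sum_{a\in[n]}\omega_{i,u}(a)\bigl(h(a)-h(\bot)\bigr).
\]
This is the expectation of $h(Y_{i,u})$ on the slice. The map $A_u$ fixes constants. For every table entry we have $\Ex_{x_u}[\psi^b_{i,u}(a)]=1$, so $\Ex_{x_u}[\omega_{i,u}(a)]=\eta/n$. In other words, averaging over $x_u$ gives the pointer its null distribution, and $A_u$ preserves means.

Suppose $h$ has mean zero. Then so does $A_uh$, and therefore $\|A_uh\|\le\|A_uh-h(\bot)\|$. Balance gives $\sum_{a\in[n]}\omega_{i,u}(a)\le2\eta$ for every $x_u$. By Cauchy--Schwarz,
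\begin{align*}
\|A_uh\|^2
&\le~2\eta\cdot\Ex_{x_u}\sum_{a\in[n]}\omega_{i,u}(a)\,|h(a)-h(\bot)|^2\\
&=~2\eta\,\|h-h(\bot)\|^2~=~2\eta\,\bigl(\|h\|^2+|h(\bot)|^2\bigr).
\end{align*}
The outcome $\bot$ has null probability $1-\eta$, so $|h(\bot)|^2\le\|h\|^2/(1-\eta)$. With $\eta=1/20$ we have $2\eta\,(1+1/(1-\eta))<1/4$. We conclude that
\begin{equation}\label{eq:contract}
\|A_uh\|\le\tfrac12\|h\|\qquad\text{whenever $h$ has mean zero.}
\end{equation}

\subsection{Many pointers}

Distinct pointers of player $i$ belong to distinct copies $u$, and the states $x_u$ are independent. So the map that sends $f$ to the function $x\mapsto\omega_{x,t}(f)$ is the tensor product $A\coloneqq\bigotimes_{u\in U_i}A_u$. Each factor preserves means, which proves the first assertion of the lemma.

Each $A_u$ sends constants to constants and mean-zero functions to mean-zero functions. Hence $Af_J$ depends only on $(x_u)_{u\in J}$ and has mean zero in each of these states. It follows that the functions $Af_J$ are orthogonal. Operator norms on Hilbert spaces multiply under tensor products, so~\eqref{eq:contract} gives $\|Af_J\|\le2^{-|J|}\|f_J\|$. Therefore
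\[
\|A(f-f^{\le m})\|^2~=~\sum_{|J|>m}\|Af_J\|^2~\le~4^{-m}\sum_J\|f_J\|^2~=~4^{-m}\|f\|^2~\le~4^{-m}.
\]
This proves Lemma~\ref{lem:marginals}.\qed

\section{Gap Lemma}\label{sec:gap}

We now prove Lemma~\ref{lem:gap}. Here $g=1$, so colors play no role. Changing one pointer affects at most two cells. It therefore changes the number of constraints, and the number satisfied by any fixed assignment, by at most $2$. There are $Kkn$ pointers. When they are independent, McDiarmid's inequality says that either count $Z$ satisfies
\begin{equation}\label{eq:mcd}
\Pr[Z\ge\Ex Z+\xi],\ \ \Pr[Z\le\Ex Z-\xi]~\le~\exp\bigl(-\xi^2/(2Kkn)\bigr).
\end{equation}

\paragraph{The case $b=1$.}
With probability $1-o(1)$, the empirical distribution of values among the copies of each $v$ is within $o(1)$ of $\mu_v$. Likewise, the empirical distribution of entries among the cells of each player $i$ is within $o(1)$ of $\mu_i$. Fix such a pair $(x,t)$. The table is then balanced and the pointers are independent.

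Consider a cell $(i,a)$ with entry $\tau$, and a position $j$. Put $q\coloneqq\mu_{v_{i,j}}(\tau(j))$. There are $(q+o(1))n$ copies of $v_{i,j}$ with value $\tau(j)$. Each points to the cell with probability $\eta/(qn)$, and no other copy of $v_{i,j}$ does. So exactly one points to it with probability $\eta e^{-\eta}+o(1)$. Different positions use disjoint sets of pointers. Hence the cell is full with probability $\lambda+o(1)$, whatever $\tau$ is.

If the cell is full, the assignment $u\mapsto\sigma_u$ satisfies its constraint exactly when $\varphi_i(\tau)=1$. In expectation there are thus $(\lambda+o(1))Kn$ constraints, of which $(\lambda c+o(1))Kn$ are satisfied. By~\eqref{eq:mcd}, with probability $1-o(1)$ both counts are within $o(n)$ of these values, and then $\val(I(Y))\ge c-o(1)$. If $c=1$, every $\tau$ in the support of $\mu_i$ satisfies $\varphi_i$, so all constraints are satisfied.

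\paragraph{The case $b=0$.}
Now $Y\sim\nu$. Each cell is full with probability $\lambda_n\coloneqq(\eta(1-\eta/n)^{n-1})^k=\lambda+o(1)$. Given that it is full, its $k$ copies are independent and uniform. By~\eqref{eq:mcd} there are $(\lambda+o(1))Kn$ constraints with probability $1-o(1)$.

Fix any assignment to $V\times[n]$. Choosing one random copy of each variable turns it into a random assignment to $T$. This assignment satisfies at most an $s$ fraction of the constraints of $T$. So the expected number of satisfied constraints of $I(Y)$ is at most $s\lambda_nKn$. By~\eqref{eq:mcd}, the number exceeds this bound by $\varepsilon\lambda Kn/2$ with probability at most $\exp(-(\varepsilon\lambda)^2Kn/(8k))$. By~\eqref{eq:K}, this is still $o(1)$ after a union bound over all $|\Sigma|^{|V|n}$ assignments. Hence $\val(I(Y))\le s+\varepsilon/2+o(1)$ with probability $1-o(1)$.\qed

\section{Applications}\label{sec:applications}

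We close with some special cases and consequences of the lower bound.

\paragraph{Max-Cut.}
Let $T$ be the complete graph on $q$ vertices. Taking every $\mu_C$ uniform on $\{01,10\}$ shows that $c=1$, while $s\le q/(2(q-1))$. For large $q$, condition~\eqref{eq:K} holds without repeating any edge. Each player then holds a matching between a different pair of vertex classes, so $I(Y)$ is a simple graph of bounded degree. Thus $\tilde\Omega(N^{1/3}/p)$ qubits are needed to distinguish bipartite graphs from graphs in which every cut contains at most a $1/2+\varepsilon$ fraction of the edges. The one-pass case, with linear space, is due to Kallaugher and Parekh~\cite{KP22}. The classical multi-pass case is due to Fei, Minzer, and Wang~\cite{FMW25}.

\paragraph{Max-DiCut.}
The complete directed graph on $q$ vertices has $c\ge1/2$ and $s\le q/(4(q-1))$. So the quantum algorithm of~\cite{KPV24} cannot be improved beyond ratio $1/2$ by giving it more passes, as long as $pS\le N^{0.33}$.

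\paragraph{Quantum queries.}
In the bounded-degree model, a query names a variable and an index $j$, and returns the $j$-th constraint containing that variable. The players can answer such a query in superposition with $O(\log n)$ qubits of communication. They pass a register around once to collect each player's constraint on that variable, and a second time to uncompute. By Section~\ref{sec:extensions}, beating the basic LP on any CSP therefore takes $\tilde\Omega(N^{1/3})$ quantum queries. This is a quantum counterpart of Yoshida's classical $\Omega(\sqrt N)$ bound~\cite{Yos11}. It includes a lower bound for testing bipartiteness, which was left open in~\cite{ACL11}; we claim no priority for that special case.

\paragraph{Optimality for communication.}
Ambainis, Childs, and Liu~\cite{ACL11} test bipartiteness with $\tilde O(N^{1/3})$ quantum queries when the degree and the distance parameter are constant. For $\varepsilon<1/2$, our hard Max-Cut instances are with high probability either bipartite or a constant distance from bipartite. The simulation of queries described above therefore solves the $K$-player problem with $\tilde O(N^{1/3})$ qubits. Its quantum communication complexity is thus $N^{1/3}$ up to polylogarithmic factors, and the exponent in~\eqref{eq:adv} cannot be raised.

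\end{document}
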